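\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\argmin}{argmin}

\begin{document}
\title{A forward--backward method with extrapolation\\ that matches the best diagonal metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Diagonal scaling often speeds up inertial forward--backward methods, but the best scaling depends on the unknown solution. We show that its convergence rate can be attained without knowing it. Consider the sum of a separable convex function and a smooth convex function whose curvature is bounded by a matrix $M$. We give a randomized variable metric method whose error after $k$ iterations is at most $\inf_D\|x^{(0)}-x^*\|_D^2/k^2$ times a polylogarithmic factor in the dimension, the infimum being over all diagonal $D\succeq M$. An iteration uses one gradient and polylogarithmically many proximal steps and products with $M$. As a consequence, a positive definite linear system can be solved with $\tO(\sqrt{\kappa^*})$ matrix--vector products, where $\kappa^*$ is its condition number after optimal diagonal scaling. The previous bound was linear in $\kappa^*$, and the square root was known only conditionally. We also prove that deterministic methods need $\Omega(\kappa^*)$ products, and that the general rate is unattainable without access to $M$.
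\end{abstract}

\section{Introduction}\label{sec:intro}
We consider the problem
\begin{equation}\label{minf}
\min_{x\in\R^n}F(x)\equiv f(x)+g(x),\qquad g(x)=\sum_{i=1}^n g_i(x_i),
\end{equation}
where the $g_i$ are proper, convex and lower semicontinuous, and $f$ is convex and differentiable on a closed box $Y\supseteq\dom(g)$. We suppose that we can multiply vectors by a symmetric positive semidefinite matrix $M$ such that
\begin{equation}\label{major}
f(x)\le f(y)+\nabla f(y)^T(x-y)+\tfrac12(x-y)^TM(x-y)\qquad\forall x,y\in Y.
\end{equation}
For instance, if $f(x)=\sum_j\varphi_j((Bx)_j)$ with $0\le\varphi_j''\le L_j$ on the relevant range, one can take $M=B^T\diag(L)B$. The setting includes linear systems, box constrained quadratic programs, the Lasso, sparse logistic regression and Poisson deblurring with a positive background.

Let $\cD$ be the set of positive definite diagonal matrices $D\succeq M$. Each $D\in\cD$ gives a valid and inexpensive forward--backward step. FISTA \cite{BT}, run in the metric $\|v\|_D^2=v^TDv$, satisfies
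\begin{equation}\label{fista}
F(x^{(k)})-F(x^*)\le\frac{2\|x^{(0)}-x^*\|_D^2}{(k+1)^2}.
\end{equation}
The matrix minimizing the right hand side depends on $x^*$. Can a method do as well as this matrix, with the cost of choosing its metrics counted? Three lines of work bear on the question.

\paragraph{Variable metric techniques with extrapolation.}
Bonettini, Porta and Ruggiero \cite{BPR} let the metric in FISTA change at every iteration. Under summability conditions on the changes they prove an $\cO(1/k^2)$ rate and convergence of the iterates, and they observe large gains from diagonal scaling in experiments. Their scheme has since been extended to inexact and strongly convex settings \cite{RC}. In these results the metrics are supplied by the user. The analysis shows that changing them preserves the order of convergence, but gives no rule that is guaranteed to find good ones.

\paragraph{Learning the metric from gradients.}
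For strongly convex $f$, let $\kappa^*$ be the least condition number obtainable by diagonal scaling. Multidimensional backtracking \cite{KPSH} needs $\cO(\sqrt n\,\kappa^*\log(1/\epsilon))$ accepted steps, and online scaling \cite{GCYU} attains $\cO(\kappa^*\log(1/\epsilon))$ asymptotically; see also \cite{TPKO}. An accelerated method given the best scaling needs only $\cO(\sqrt{\kappa^*}\log(1/\epsilon))$ steps. Accelerated versions \cite{ENV,Kov} of AdaGrad \cite{DHS} have bounds in which $\|x^{(0)}-x^*\|_D^2$ is replaced by $\tr D$ times a squared $\ell_\infty$ radius, which can be larger by a factor $n$ or more.

\paragraph{Optimal diagonal preconditioning.}
For linear systems the question goes back to \cite{FS,vdS}. Jambulapati, Li, Musco, Shiragur, Sidford and Tian \cite{JLMSST} compute a nearly optimal scaling with $\tO((\kappa^*)^{3/2})$ matrix--vector products. They also prove that Jacobi scaling has condition number at most $(\kappa^*)^2$, and that this is tight. It yields a solver with $\tO(\kappa^*)$ products, which to our knowledge is the best bound so far in terms of $\kappa^*$. They identify $\tO(\sqrt{\kappa^*})$ as the optimal target, and obtain it conditionally on a conjectured solver for mixed packing--covering semidefinite programs.

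\paragraph{Main contribution.}
We answer the question affirmatively, up to logarithmic factors. If the diagonal of $M$ is known, the iterates of Algorithm \ref{alg:main} satisfy, with high probability,
\begin{equation}\label{intro-rate}
F(x^{(k)})-F(x^*)\le\frac{\cO(\log^6(2n))}{(k+1)^2}\,\inf_{D\in\cD}\|x^{(0)}-x^*\|_D^2\qquad\forall k\ge1
\end{equation}
(Theorem \ref{thm:main}). Each iteration uses one gradient and polylogarithmically many proximal steps and products with $M$. There is no parameter to tune, and the metrics need not converge. Restarting the method solves linear systems with $\tO(\sqrt{\kappa^*})$ products, unconditionally. For consistent overdetermined systems with optimal row scaling, it lowers the exponent of the condition number from the $3/2$ of \cite{JLMSST} to $1/2$ (Corollary \ref{cor:lin}).

Both resources of the method are necessary. In dimension polynomial in $\kappa^*$, every deterministic solver needs $\Omega(\kappa^*)$ products (Theorem \ref{thm:det}), so randomization gives a quadratic speedup for this problem. Moreover, no method using only values and gradients of $f$ achieves \eqref{intro-rate}, even with randomization (Theorem \ref{thm:bb}).

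The method never computes an optimal scaling. At each step it finds a metric that is nearly the best one for that step alone. This is a pure packing problem, and it only has to be solved crudely. A nonlinear extrapolation rule then accumulates momentum across these unrelated metrics.

Section \ref{sec:basic} contains preliminary facts. The method is described and analyzed in Section \ref{sec:method}, and the lower bounds are proved in Section \ref{sec:lower}. Section \ref{sec:concl} discusses limitations and open questions.

\section{Notation, definitions and basic results}\label{sec:basic}
Products, quotients, powers, absolute values, maxima and inequalities of vectors are componentwise, with $0/0=0$. We write $\one$ for the vector of ones, $\one_I$ for the indicator vector of a set $I$, and $e_i$ for the coordinate vectors. The symbol $\tO$ hides factors polylogarithmic in the dimension, the scaled condition number, and the inverses of the accuracy and the failure probability. Arithmetic is exact. We make the following assumptions.
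\begin{itemize}
\item[(A1)] $g(x)=\sum_i g_i(x_i)$, with $g_i:\R\to\R\cup\{\infty\}$ proper, convex and lower semicontinuous.
\item[(A2)] $Y\supseteq\dom(g)$ is a product of closed, possibly unbounded, intervals. The function $f$ is convex and differentiable on $Y$ and satisfies \eqref{major}.
\item[(A3)] $1\le M_{ii}\le\Gamma$ for all $i$, where $\Gamma$ is known.
\end{itemize}
If the diagonal of $M$ is positive and known, a diagonal change of variables gives $\Gamma=1$ and leaves the infimum in \eqref{intro-rate} unchanged. Otherwise crude bounds on the diagonal suffice, since our estimates depend only on $\log\Gamma$. We fix
\begin{equation}\label{const}
\omega=\frac1{2n\Gamma},\qquad q=\text{the least even integer with }2^q\ge\frac3\omega,\qquad C=768q^2 .
\end{equation}
Thus $q\ge4$ and $q=\cO(\log(2n\Gamma))$.

\begin{Def}
The set of valid steplengths is
\[
\cP=\{p\in\R^n:\ p\ge0,\ M^{1/2}\diag(p)M^{1/2}\preceq I\}.
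\]
For $c\ge0$ and $v\in\R^n$ we set $S(c)=\max_{p\in\cP}p^Tc$ and $R(v)=\inf_{D\in\cD}\|v\|_D$.
\end{Def}

\begin{Lemma}\label{lem:P}
The set $\cP$ is compact and convex, lies in $[0,1]^n$, and contains $0$, $2\omega\one$ and every $e_i/\Gamma$. A positive vector $p$ belongs to $\cP$ if and only if $\diag(p)^{-1}\in\cD$. The function $S$ is monotone, subadditive and positively homogeneous, and
\begin{equation}\label{Sprop}
\|c\|_\infty/\Gamma\le S(c)\le\one^Tc,\qquad s^Tv\le S(s^2)^{1/2}R(v)\quad\forall s,v\in\R^n.
\end{equation}
\end{Lemma}
\begin{proof}
With $P=\diag(p)$, the matrices $M^{1/2}PM^{1/2}$ and $P^{1/2}MP^{1/2}$ have the same eigenvalues. The largest lies between $\max_ip_iM_{ii}$ and $\sum_ip_iM_{ii}$. This and the definitions give everything except the last inequality, which follows from $s^Tv\le\|s\|_{D^{-1}}\|v\|_D\le S(s^2)^{1/2}\|v\|_D$ for $D\in\cD$.
\end{proof}

Given $\tilde y\in\R^n$, let $y=\Pi_Y(\tilde y)$ be its projection onto $Y$, which is the same in all diagonal metrics. For $p>0$ define the forward--backward point and its residual by
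\begin{equation}\label{fb}
T(\tilde y,p)=\argmin_x\Big\{g(x)+\nabla f(y)^Tx+\sum_i\frac{(x_i-y_i)^2}{2p_i}\Big\},\qquad
G(\tilde y,p)=\frac{\tilde y-T(\tilde y,p)}{p}.
\end{equation}
The next inequality is standard; the treatment of the projection is that of \cite{BPR}.

\begin{Lemma}\label{lem:fb}
Let $p\in\cP$ be positive, $x^+=T(\tilde y,p)$ and $G=G(\tilde y,p)$. Then
\[
F(x^+)\le F(w)+G^T(\tilde y-w)-\tfrac12p^TG^2\qquad\forall w\in\dom(g).
\]
\end{Lemma}
\begin{proof}
Put $D=\diag(p)^{-1}$ and $Q(x)=f(y)+\nabla f(y)^T(x-y)+g(x)+\frac12\|x-y\|_D^2$. By \eqref{major}, the strong convexity of $Q$ and the convexity of $f$,
\[
F(x^+)\le Q(x^+)\le Q(w)-\tfrac12\|w-x^+\|_D^2\le F(w)+\tfrac12\|w-y\|_D^2-\tfrac12\|w-x^+\|_D^2 .
\]
Since $w\in Y$, we have $\|w-y\|_D\le\|w-\tilde y\|_D$. Substitute $x^+=\tilde y-pG$ and expand.
\end{proof}

\begin{Lemma}\label{lem:mono}
For fixed $\tilde y$, the component $G_i(\tilde y,p)$ depends only on $p_i$. Moreover $|G_i|$ is nonincreasing and $p_i|G_i|$ is nondecreasing in $p_i$.
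\end{Lemma}
\begin{proof}
The first claim follows from (A1). Let $a,a'$ be the values of $y_i-T_i$ at $p_i=\alpha$ and $p_i=\alpha'>\alpha$. Monotonicity of $\partial g_i$ gives $(a/\alpha-a'/\alpha')(a-a')\le0$. Expanding and using $aa'\le|a||a'|$, we get
\[
(|a|/\alpha-|a'|/\alpha')(|a|-|a'|)\le0 .
\]
If $|a|>|a'|$, both factors would be positive. If $|a|/\alpha<|a'|/\alpha'$, both would be negative. Hence $|a|\le|a'|$ and $|a|/\alpha\ge|a'|/\alpha'$. Finally $T\in Y$ implies $p_i|G_i|=|\tilde y_i-y_i|+|y_i-T_i|$, and the first summand does not depend on $p_i$.
\end{proof}

We also use the Lieb--Thirring trace inequality \cite{LT,Ar}: for symmetric positive semidefinite matrices $E,H$ and a positive integer $q$,
\begin{equation}\label{LT}
\tr\big[(E^{1/2}HE^{1/2})^q\big]\le\tr(E^qH^q).
\end{equation}

\section{A variable metric inertial method with balanced steplengths}\label{sec:method}
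The method calls one subroutine twice per iteration: once to choose the metric and once to control the extrapolation. We describe the subroutine first.

\subsection{Choice of the metric}
By Lemma \ref{lem:fb}, the progress of a step is measured by $p^TG^2$. We would like it to be comparable with $S(G^2)$, the largest value that any valid steplengths give to the same residual. For $g=0$ this is the notion of competitiveness of \cite{KPSH}. In general $G$ itself depends on $p$, which leads to the following formulation.

\begin{Def}
A \emph{demand} is a map $d(p)=(d_i(p_i))_{i=1}^n$, with each $d_i:(0,\infty)\to[0,\infty)$ nonincreasing, such that for every $p\in[\omega,1]^n$
\begin{equation}\label{adm}
p^Td(p)=0\qquad\text{or}\qquad p^Td(p)\ge\omega^3\,\one^Td(\omega\one).
\end{equation}
A vector $p$ \emph{balances} $d$ if $p\in\cP$, $p\ge\omega\one$ and $S(d(p))\le C\,p^Td(p)$.
\end{Def}

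Algorithm \ref{alg:bal} increases the steplengths whose demand is large relative to their contribution to a Schatten norm. This design, with its use of trace inequalities and random sketches, comes from width-independent packing algorithms \cite{Yo,ALO,JLT}. The new requirement here is that the objective vector $d(p)$ varies with $p$.

\begin{algorithm}[ht]
\caption{$\textsc{Balance}(d,\delta')$}\label{alg:bal}
Set $p^0=\omega\one$, $J=3q^3$, $\ell=\lceil11\ln(2nJ/\delta')\rceil$, $B_j=2^{j/(3q^2)}$ and $\tau_j=2^{-j/q^2}\,\one^Td(\omega\one)$.

\textsc{For} $j=0,1,\dots,J$
\begin{description}
\item[\normalfont\textsc{Step 1.}] Set $W_j=(p^j)^Td(p^j)$. If $W_j=0$, $W_j\ge\tau_j$ or $j=J$, return $p^j$.
\item[\normalfont\textsc{Step 2.}] Let $H_j=2\diag(p^j)^{1/2}M\diag(p^j)^{1/2}$. Draw fresh independent standard Gaussian vectors $\xi_1,\dots,\xi_\ell$ and compute $\hat\sigma^j=\frac1\ell\sum_{r=1}^\ell(H_j^{q/2}\xi_r)^2$.
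\item[\normalfont\textsc{Step 3.}] Let $I_j=\{i:\ 12q^2\tau_j\hat\sigma^j_i\le B_j\,p^j_i\,d_i(p^j_i)\}$. Set $p^{j+1}_i=2^{1/q}p^j_i$ for $i\in I_j$, and $p_i^{j+1}=p_i^j$ otherwise.
\end{description}
\textsc{End}
\end{algorithm}

\begin{Lemma}\label{lem:bal}
For any demand $d$ and $\delta'\in(0,1)$, the output of Algorithm \ref{alg:bal} balances $d$ with probability at least $1-\delta'$. The algorithm uses $\cO(q^3)$ evaluations of $d$ and $\cO(q^4(q+\log(1/\delta')))$ products with $M$ and vector operations.
\end{Lemma}
\begin{proof}
There are at most $J\ell q/2$ products, which gives the cost. Let $\sigma^j$ be the diagonal of $H_j^q$. Conditionally on the past, $\ell\hat\sigma^j_i/\sigma^j_i$ has the $\chi^2_\ell$ distribution. The Chernoff bound $(ze^{1-z})^{\ell/2}$ at $z=1/2$ and $z=2$ shows that $\hat\sigma^j_i/\sigma^j_i\notin[1/2,2]$ with probability at most $2e^{-\ell/11}$. Hence, with probability at least $1-\delta'$, we have $\sigma^j/2\le\hat\sigma^j\le2\sigma^j$ in every round. We argue on this event.

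\emph{Validity.} We claim that $\tr H_j^q\le B_j$ for every $j$ reached. This holds for $j=0$, since $\tr H_0\le2\omega n\Gamma=1$. If round $j$ does not return, then $0<W_j<\tau_j$. Applying \eqref{LT} with $E=\diag(p^{j+1}/p^j)$ gives
\[
\tr H_{j+1}^q\le\tr H_j^q+\sum_{i\in I_j}\sigma^j_i\le B_j+\frac{B_jW_j}{6q^2\tau_j}\le B_j\Big(1+\frac1{6q^2}\Big)\le B_{j+1}.
\]
As $B_j\le B_J=2^q$, we get $\|H_j\|\le2$, that is, $p^j\in\cP$. In particular $p^j\in[\omega,1]^n$, so each coordinate is increased at most $q\log_2(1/\omega)\le q^2$ times.

\emph{Coordinates that are not increased.} Let $K_j=2M^{1/2}\diag(p^j)M^{1/2}$, which has the same eigenvalues as $H_j$. Then $\sigma^j_i/p^j_i=2[M^{1/2}K_j^{q-1}M^{1/2}]_{ii}$. For any $p\in\cP$, H\"older's inequality yields
\[
p^T(\sigma^j/p^j)=2\tr\big(K_j^{q-1}M^{1/2}\diag(p)M^{1/2}\big)\le2\tr K_j^{q-1}\le2n^{1/q}B_j^{1-1/q}\le4B_j .
\]
For $i\notin I_j$ we have $d_i(p_i^j)\le24q^2\tau_j\sigma^j_i/(B_jp^j_i)$. Therefore
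\begin{equation}\label{cert}
S\big(d(p^j)\one_{I_j^c}\big)\le96q^2\tau_j .
\end{equation}

\emph{All coordinates.} Let $j$ be the round that returns. If $j<2q^2$, then $S(d(p^j))\le\one^Td(p^0)=\tau_0\le4\tau_j$. Otherwise, each $i$ lies outside $I_l$ for at least $q^2$ of the rounds $l=j-2q^2,\dots,j-1$. In these rounds $d(p^l)\ge d(p^j)$ and $\tau_l\le4\tau_j$. By \eqref{cert},
\[
S(d(p^j))\le\frac1{q^2}\sum_{l=j-2q^2}^{j-1}S\big(d(p^l)\one_{I_l^c}\big)\le768q^2\tau_j .
\]
In both cases $S(d(p^j))\le C\tau_j$. At the return we have $W_j=0$ or $W_j\ge\tau_j$; for $j=J$ this follows from \eqref{adm} and $2^{-3q}\le\omega^3$. If $W_j=0$, then $d(p^j)=0$. So $S(d(p^j))\le CW_j$ in either case.
\end{proof}

\subsection{Description of the method}
The method is stated in Algorithm \ref{alg:main}. Steps 1 and 2 are an extrapolation--projection step and a variable metric forward--backward step. The usual extrapolation, used in \cite{BT,BPR}, corresponds to $z^{(k+1)}=z^{(k)}-p^{(k)}h^{(k)}$. It ties the momentum to the metric, and its analysis requires the metric to stabilize.

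Steps 3--5 instead accumulate the unscaled residuals in $s^{(k)}$ and multiply the sum by the weights $(s^{(k)}/\lambda^{(k)})^q$. The nondecreasing thresholds $\lambda^{(k)}$ keep these weights in $\cP$. Analyzing acceleration through the regret of an auxiliary sequence follows \cite{Ne,AO}, and potentials of logarithmic degree are familiar from the $p$-norm algorithms of online learning \cite{Ge}.

\begin{algorithm}[ht]
\caption{Inertial forward--backward method with balanced steplengths}\label{alg:main}
Choose $x^{(0)}\in\dom(g)$ and $\delta\in(0,1)$. Set $z^{(0)}=x^{(0)}$, $s^{(0)}=\lambda^{(0)}=0$, $\eta=1/(24qC)$, $\delta_k=\delta/(2(k+1)(k+2))$, $t_0=1$ and $t_{k+1}=(1+\sqrt{1+4t_k^2})/2$.

\textsc{For} $k=0,1,2,\dots$
\begin{description}
\item[\normalfont\textsc{Step 1.}] Set $\tilde y^{(k)}=x^{(k)}+(z^{(k)}-x^{(k)})/t_k$ and evaluate $\nabla f$ at $\Pi_Y(\tilde y^{(k)})$.
\item[\normalfont\textsc{Step 2.}] With $d^{(k)}(p)=G(\tilde y^{(k)},p)^2$, set
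\[
p^{(k)}=\textsc{Balance}(d^{(k)},\delta_k),\qquad x^{(k+1)}=T(\tilde y^{(k)},p^{(k)}),\qquad h^{(k)}=t_kG(\tilde y^{(k)},p^{(k)}).
\]
\item[\normalfont\textsc{Step 3.}] Set $s^{(k+1)}=s^{(k)}-h^{(k)}$ and
\[
\mu^{(k)}=\max\{\lambda^{(k)},q|h^{(k)}|\},\quad
\bar\lambda^{(k)}=\max\{\mu^{(k)},\sqrt\omega\,\|\mu^{(k)}\|_\infty\one\},\quad
\rho^{(k)}=\big(s^{(k+1)}/\bar\lambda^{(k)}\big)^q .
\]
\item[\normalfont\textsc{Step 4.}] Let $\bar d^{(k)}_i(\alpha)=(\bar\lambda^{(k)}_i)^2$ for $\alpha<\rho_i^{(k)}$, and $0$ otherwise. Set $\pi^{(k+1)}=\textsc{Balance}(\bar d^{(k)},\delta_k)$ and
\[
\lambda_i^{(k+1)}=2\bar\lambda_i^{(k)}\ \text{ if }\pi_i^{(k+1)}<\rho_i^{(k)},\qquad\lambda_i^{(k+1)}=\bar\lambda_i^{(k)}\ \text{ otherwise}.
\]
\item[\normalfont\textsc{Step 5.}] Set $z^{(k+1)}=x^{(0)}+\eta\,\big(s^{(k+1)}/\lambda^{(k+1)}\big)^q\,s^{(k+1)}$.
\end{description}
\textsc{End}
\end{algorithm}

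If $h^{(0)}=0$, then $x^{(0)}$ is a fixed point of a forward--backward map, hence a minimizer, and the iterates remain there. We exclude this case, so that $\bar\lambda^{(k)}>0$ for all $k$.

Both maps passed to \textsc{Balance} are demands. For $d^{(k)}$, Lemma \ref{lem:mono} gives monotonicity and $\alpha d_i^{(k)}(\alpha)\ge\alpha^2d_i^{(k)}(\alpha)\ge\omega^2d_i^{(k)}(\omega)$ for $\alpha\in[\omega,1]$. For $\bar d^{(k)}$, Step 3 gives $(\bar\lambda_i^{(k)})^2\ge\omega\|\bar\lambda^{(k)}\|_\infty^2$. A nonzero value of $p^T\bar d^{(k)}(p)$ with $p\ge\omega\one$ is thus at least $\omega^2\|\bar\lambda^{(k)}\|_\infty^2\ge\omega^3\one^T\bar d^{(k)}(\omega\one)$.

Since $\sum_k2\delta_k=\delta$, with probability at least $1-\delta$ every call returns a balancing vector. The lemmas of the next subsection hold on this event.

\subsection{Convergence rate analysis}
We use the notation $\pi^{(0)}=\omega\one$ and
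\[
\zeta^{(k)}=\Big(\frac{s^{(k)}}{\lambda^{(k)}}\Big)^qs^{(k)},\qquad c^{(k)}=\bar d^{(k)}(\pi^{(k+1)}),\qquad
U_k=\sum_{j<k}S\big((h^{(j)})^2\big),\qquad V_k=\sum_{j<k}S(c^{(j)}).
\]
The first lemma bounds the error by an expression in which the individual metrics no longer appear.

\begin{Lemma}\label{lem:regret}
For $k\ge1$ and $u\in\dom(g)$,
\[
t_{k-1}^2\big(F(x^{(k)})-F(u)\big)\le(s^{(k)})^T(u-x^{(0)})+\eta\sum_{j<k}(h^{(j)})^T\zeta^{(j)}-\frac{U_k}{2C}.
\]
\end{Lemma}
\begin{proof}
Let $v_j=F(x^{(j)})-F(u)$. Apply Lemma \ref{lem:fb} at iteration $j$ with $w=(1-1/t_j)x^{(j)}+u/t_j$, for which $\tilde y^{(j)}-w=(z^{(j)}-u)/t_j$. Using the convexity of $F$ and multiplying by $t_j^2$, we obtain
\[
t_j^2v_{j+1}\le(t_j^2-t_j)v_j+(h^{(j)})^T(z^{(j)}-u)-\tfrac12(p^{(j)})^T(h^{(j)})^2 .
\]
Since $p^{(j)}$ balances $d^{(j)}$, we have $(p^{(j)})^T(h^{(j)})^2\ge S((h^{(j)})^2)/C$. Sum over $j<k$, using $t_0=1$, $t_j^2-t_j=t_{j-1}^2$, $z^{(j)}=x^{(0)}+\eta\zeta^{(j)}$ and $\sum_{j<k}h^{(j)}=-s^{(k)}$.
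\end{proof}

Next we show that the thresholds dominate $s^{(k)}$, and we bound their growth.

\begin{Lemma}\label{lem:lambda}
For all $k\ge0$ we have $(s^{(k)}/\lambda^{(k)})^q\le\pi^{(k)}$, and in particular $|s^{(k)}|\le\lambda^{(k)}$. Moreover,
\[
S\big((\lambda^{(k)})^2\big)\le2q^2U_k+6V_k .
\]
\end{Lemma}
\begin{proof}
Both claims are trivial for $k=0$. If the first holds at $k$, then $|s^{(k+1)}|\le\lambda^{(k)}+|h^{(k)}|\le(1+1/q)\bar\lambda^{(k)}$, so $\rho^{(k)}\le3\cdot\one$. If coordinate $i$ is doubled in Step 4, its new weight is at most $3\cdot2^{-q}\le\omega\le\pi_i^{(k+1)}$. Otherwise its weight is $\rho_i^{(k)}\le\pi_i^{(k+1)}$. This proves the first claim.

Put $\phi_j=\omega\|\mu^{(j)}\|_\infty^2$ and $\phi_{-1}=0$. This sequence is nondecreasing and $(\mu^{(j)})^2\ge(\lambda^{(j)})^2\ge\phi_{j-1}\one$. Hence the three updates leading from $\lambda^{(j)}$ to $\lambda^{(j+1)}$ give
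\[
(\lambda^{(j+1)})^2-(\lambda^{(j)})^2\le q^2(h^{(j)})^2+(\phi_j-\phi_{j-1})\one+3c^{(j)} .
\]
Summing and applying $S$ yields $S((\lambda^{(k)})^2)\le q^2U_k+n\phi_{k-1}+3V_k$. By \eqref{Sprop}, $n\phi_{k-1}\le\|\lambda^{(k)}\|_\infty^2/(2\Gamma)\le\frac12S((\lambda^{(k)})^2)$, and the second claim follows.
\end{proof}

The key point is that doubling thresholds also produces a negative term, which will pay for their growth.

\begin{Lemma}\label{lem:pot}
For all $k\ge1$,
\[
\sum_{j<k}(h^{(j)})^T\zeta^{(j)}\le6qU_k-\frac{V_k}{7qC}.
\]
\end{Lemma}
\begin{proof}
Define $\psi(s,\lambda)=s^2(s/\lambda)^q/(q+2)$. It is nonnegative and nonincreasing in $\lambda$, with $\partial_s\psi=s(s/\lambda)^q$ and $\partial_s^2\psi=(q+1)(s/\lambda)^q$. Fix an iteration $j$ and a coordinate. We drop both indices and mark quantities of index $j+1$ by a plus sign. We first show that
\begin{equation}\label{pot1}
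\psi(s^+,\bar\lambda)\le\psi(s,\lambda)-h\zeta+6q\,\pi h^2 .
\end{equation}
This is clear if $h=0$, so let $h\ne0$; then $\mu>0$. By Lemma \ref{lem:lambda}, $|s|/\mu\le\pi^{1/q}$. Also $|h|/\mu\le1/q$, and $\pi^{1/q}\ge1/2$ because $\pi\ge\omega\ge2^{-q}$. On the segment from $s$ to $s^+=s-h$ we therefore have
\[
\partial_s^2\psi(\cdot,\mu)\le(q+1)\big(\pi^{1/q}+1/q\big)^q\le(q+1)\pi(1+2/q)^q\le e^2(q+1)\pi .
\]
If $\mu=\lambda$, then $\partial_s\psi(s,\mu)=\zeta$. If $\mu>\lambda$, then $\lambda<q|h|$ and $\partial_s\psi(s,\mu)$ lies between $0$ and $\zeta$, so that
\[
|\partial_s\psi(s,\mu)-\zeta|\le|\zeta|\le\pi\lambda\le q\pi|h| .
\]
In both cases Taylor's formula gives
\[
\psi(s^+,\mu)\le\psi(s,\mu)-h\zeta+\big(q+\tfrac12e^2(q+1)\big)\pi h^2 .
\]
For $q\ge4$ the last coefficient is at most $6q$. Since $\lambda\le\mu\le\bar\lambda$, \eqref{pot1} follows.

Now consider Step 4. If the coordinate is doubled, then $c=\bar\lambda^2$ and $\rho>\pi^+\ge2^{-q}$, whence $(s^+)^2\ge\bar\lambda^2/4$. Thus
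\begin{equation}\label{pot2}
\psi(s^+,\bar\lambda)-\psi(s^+,\lambda^+)=\frac{(1-2^{-q})\rho\,(s^+)^2}{q+2}\ge\frac{15\,\pi^+c}{64(q+2)}\ge\frac{\pi^+c}{7q}.
\end{equation}
If it is not doubled, the first and last expressions in \eqref{pot2} both vanish. Let $\Psi_j=\sum_i\psi(s_i^{(j)},\lambda_i^{(j)})$. We sum \eqref{pot1} and \eqref{pot2} over the coordinates. Since $\pi^{(j)}\in\cP$ and $\pi^{(j+1)}$ balances $\bar d^{(j)}$,
\[
\Psi_{j+1}\le\Psi_j-(h^{(j)})^T\zeta^{(j)}+6qS\big((h^{(j)})^2\big)-\frac{S(c^{(j)})}{7qC}.
\]
The result follows by summing over $j<k$, because $\Psi_0=0$ and $\Psi_k\ge0$.
\end{proof}

These three lemmas combine to give our main result.

\begin{Thm}\label{thm:main}
Assume (A1)--(A3) and let $\Lambda=1008q^2C^2=\cO(\log^6(2n\Gamma))$. With probability at least $1-\delta$, the iterates of Algorithm \ref{alg:main} satisfy
\begin{equation}\label{rate}
F(x^{(k)})-F(u)\le\frac{\Lambda}{(k+1)^2}\,\inf_{D\in\cD}\|u-x^{(0)}\|_D^2
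\end{equation}
simultaneously for all $k\ge1$ and all $u\in\dom(g)$. Iteration $k$ uses one gradient of $f$, $\cO(q^3)$ proximal steps for $g$ in diagonal metrics, and $\cO(q^4(q+\log((k+2)/\delta)))$ products with $M$ and vector operations.
\end{Thm}
\begin{proof}
Write $R=R(u-x^{(0)})$ and $Z=2q^2U_k+6V_k$. By \eqref{Sprop} and Lemma \ref{lem:lambda}, $(s^{(k)})^T(u-x^{(0)})\le R\sqrt Z$. Lemmas \ref{lem:regret} and \ref{lem:pot}, with $\eta=1/(24qC)$, give
\[
t_{k-1}^2\big(F(x^{(k)})-F(u)\big)\le R\sqrt Z-\frac{U_k}{4C}-\frac{V_k}{168q^2C^2}\le R\sqrt Z-\frac Z\Lambda\le\frac{\Lambda R^2}4 .
\]
Since $t_{k-1}\ge(k+1)/2$, this is \eqref{rate}. The cost follows from Lemma \ref{lem:bal}.
\end{proof}

\paragraph{Remark.} If $p\in\cP$ is positive on the support $I$ of $v$, mixing it with $2\omega\one$ shows that $R(v)^2\le\sum_{i\in I}v_i^2/p_i$. Taking $p=\one_I/\|M_{II}\|$, where $M_{II}$ is the principal submatrix, gives
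\begin{equation}\label{sparse}
R(v)^2\le\|M_{II}\|\,\|v\|_2^2 .
\end{equation}
So from $x^{(0)}=0$ the method has, up to the factor $\Lambda$, the bound that FISTA would have if it were told the support of the solution. No metric fixed in advance gives this in \eqref{fista}. Indeed, for $M=\one\one^T$ we have $R(e_i)=1$ for all $i$, whereas each $D\in\cD$ satisfies $\sum_iD_{ii}^{-1}\le1$ and so has an entry $D_{ii}\ge n$.

\paragraph{Remark.} Separability of $g$ serves only to compute $p^{(k)}$ quickly. Let $Y=\R^n$ and let $g$ be any proper, convex, lower semicontinuous function. The optimal value in \eqref{fb} is differentiable in $p>0$, with gradient $-G^2/2$. At a minimizer $p$ of this value over $\frac12\cP+\omega\one\subseteq\cP$, the first order condition gives $S(G^2)\le2p^TG^2$. With this choice in Step 2, the proof of \eqref{rate} is unchanged, but we have no comparable bound on the cost of an iteration.

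\subsection{Linear convergence and linear systems}
The usual restart argument turns \eqref{rate} into a linear rate governed by the best diagonal metric.

\begin{Cor}\label{cor:restart}
Assume (A1)--(A3). Let \eqref{minf} have a nonempty solution set $X^*$ and optimal value $F^*$. Suppose that, for a given $\kappa\ge1$, some unknown $D\in\cD$ satisfies
\begin{equation}\label{qg}
F(x)-F^*\ge\frac1{2\kappa}\min_{u\in X^*}\|x-u\|_D^2\qquad\forall x\in\dom(g).
\end{equation}
Let $\epsilon\in(0,1/2]$. With probability at least $1-\delta$, restarting Algorithm \ref{alg:main} yields a point $x$ with $F(x)-F^*\le\epsilon(F(x^{(0)})-F^*)$ after $\cO(q^3\sqrt\kappa\log(1/\epsilon))$ iterations in total.
\end{Cor}
\begin{proof}
By \eqref{rate} and \eqref{qg}, a run of $K=\lceil2\sqrt{\Lambda\kappa}\rceil$ iterations halves the error. Perform $r=\lceil\log_2(1/\epsilon)\rceil$ runs with failure probability $\delta/r$ each, starting every run at the output of the previous one.
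\end{proof}

If $\kappa$ is unknown, one can repeat the procedure for $K=1,2,4,\dots$ and keep the point with the least objective value. Accuracy $\epsilon$ is reached within the same order of iterations.

For a positive definite $A$ and a matrix $B$ of full column rank, define
\[
\kappa^*(A)=\inf_P\operatorname{cond}(P^{1/2}AP^{1/2}),\qquad\kappa^*_{\rm row}(B)=\inf_P\operatorname{cond}(B^TPB),
\]
where $P$ ranges over the positive definite diagonal matrices.

\begin{Cor}\label{cor:lin}
Each of the following holds with probability at least $1-\delta$.
\begin{itemize}
\item[(i)] Let $A$ be positive definite with known diagonal, and let $\kappa\ge\kappa^*(A)$. Given $b=Ax^*$, one can find $x$ with $\|x-x^*\|_A^2\le\epsilon\|x^*\|_A^2$ using $\tO(\sqrt\kappa)$ products with $A$ and vector operations.
\item[(ii)] Let $B$ have full column rank and known row norms, and let $\kappa\ge\kappa^*_{\rm row}(B)$. Given $b=Bx^*$, one can find $x$ with $\|x-x^*\|_2^2\le\epsilon\|x^*\|_2^2$ using $\tO(\sqrt\kappa)$ products with $B$ and $B^T$ and vector operations.
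\end{itemize}
For explicit matrices, the running time is $\tO(\sqrt\kappa)$ times the number of nonzero entries.
\end{Cor}
\begin{proof}
We apply Corollary \ref{cor:restart} with $g=0$, $Y=\R^n$, $\Gamma=1$ and starting point $0$.

(i) Scale $A$ to have unit diagonal, which preserves $\kappa^*(A)$ and the error measure. Take $f(x)=\frac12x^TAx-b^Tx$ and $M=A$. Some diagonal $D$ satisfies $D/(2\kappa)\preceq A\preceq D$. As $f(x)-f(x^*)=\frac12\|x-x^*\|_A^2$, condition \eqref{qg} holds with $2\kappa$.

(ii) Delete the zero rows and normalize the others. Take $M=BB^T$ and
\[
f(v)=\tfrac12\|B^Tv\|_2^2-b^Tv=\tfrac12\|B^Tv-x^*\|_2^2-\tfrac12\|x^*\|_2^2 .
\]
Choose a positive diagonal $P$ with $I/(2\kappa)\preceq B^TPB\preceq I$. Then $D=P^{-1}\succeq M$. Given $v$, let $r=x^*-B^Tv$. The point $u=v+PB(B^TPB)^{-1}r$ minimizes $f$, and $\|u-v\|_D^2=r^T(B^TPB)^{-1}r\le2\kappa\|r\|_2^2$. Hence \eqref{qg} holds with $2\kappa$, and we return $x=B^Tv$ for the computed $v$.
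\end{proof}

In (i) it is enough to know that $1\le A_{ii}\le2$, by taking $\Gamma=2$. The square root cannot be improved in general: up to logarithms, randomized solvers need it already in terms of the unscaled condition number \cite{BHSW}; see also \cite{DEM}.

\section{Lower bounds}\label{sec:lower}
The notation in each of the two proofs below is local to that proof.

\subsection{Randomization is necessary}
If $1\le A_{ii}\le2$ and $D/\kappa\preceq A\preceq D$, then $I\preceq D\preceq2\kappa I$, so $\operatorname{cond}(A)\le2\kappa^2$. The conjugate gradient method thus halves the error with $\cO(\kappa^*(A))$ products. We show that no deterministic method does better. The proof uses the classical resisting oracle \cite{NY}. That argument hides a tridiagonal matrix by an arbitrary rotation, which gives no control on diagonal scalings. We instead hide it in a Haar-type basis adapted to an unknown set of coordinates.

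\begin{Thm}\label{thm:det}
Let $\nu\ge2$ be even and $n=6\cdot10^6\nu^{13}$. Consider a deterministic algorithm that receives $b\in\R^n$, makes at most $\nu^2/2$ adaptive queries $x\mapsto Ax$, and outputs $\hat x$. There are $b\neq0$ and a positive definite $A$, with $1\le A_{ii}\le2$ and $\kappa^*(A)\le300\nu^2$, such that $x^*=A^{-1}b$ satisfies
\[
\|\hat x-x^*\|_A^2\ge\tfrac12\|x^*\|_A^2 .
\]
\end{Thm}
\begin{proof}
It suffices to obtain $|A_{ii}-1|\le1/4$, since all data and answers can then be multiplied by $4/3$.

\emph{A family of matrices.} Let $N=3\cdot10^6\nu^{11}$ and split the indices into $\nu$ blocks of size $2\nu N$. A \emph{configuration} consists of signs $\varepsilon\in\{\pm1\}^n$ and, in each block $s$, disjoint groups $G_{s,1},\dots,G_{s,\nu}$ of size $N$. The other $\nu N$ indices of the block form its \emph{remainder}. For $x\in\R^n$, let $m_{s,j}$ and $\mu_s$ be $\sqrt{\nu N}$ times the averages of $\varepsilon_ix_i$ over $G_{s,j}$ and over the remainder, respectively. With $m_{s,0}=0$, define the linear forms
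\[
w_{s,j}=a_{s,j}^Tx=\mu_s-m_{s,j}+\frac1\nu\sum_{l=j+1}^{\nu}(m_{s,l}-m_{s,j}),\qquad0\le j\le\nu .
\]
Let $R_{s,j}$ be block $s$ with its first $j$ groups removed. The vector $\sqrt{\nu N}\,\varepsilon a_{s,j}$ equals $1$ on $R_{s,j}$, equals $-(2\nu-j)$ on $G_{s,j}$ if $j\ge1$, and vanishes elsewhere. For $j\ge1$ its entries sum to zero. Hence the $L=\nu(\nu+1)$ vectors $a_{s,j}$ are orthogonal, and their norms do not depend on the configuration. They span the space $E$ of vectors $x$ for which $\varepsilon x$ is constant on every group and every remainder. Note that $a_{s,j}$ is determined by the signs and the first $j$ groups of block $s$.

Number the pairs $(s,j)$ lexicographically by $l=1,\dots,L$. Let $V'$ have columns $v_l'=a_l/\|a_l\|_2$. Put $\gamma_l=1$ if $l$ is the last pair of a block and $\gamma_l=\nu$ otherwise, so that the numbers $1/\gamma_l$ sum to $2$ over each block. With $w_{L+1}=0$, set
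\[
Q(x)=\sum_{l=1}^L\gamma_l(w_l-w_{l+1})^2=x^TV'TV'^Tx,\qquad A'=I+V'(T-I)V'^T .
\]
Here $T$ is symmetric, tridiagonal and independent of the configuration.

Let $D$ be diagonal, equal to $\nu^2$ on the groups and to $1$ on the remainders. We claim that
\begin{equation}\label{ideal}
D/(6\nu^2)\preceq A'\preceq24D .
\end{equation}
Both matrices preserve $E$ and $E^\perp$. On $E^\perp$ the claim holds because $A'=I$ there. For $x\in E$ we have $x^TA'x=Q(x)$ and
\[
\|x\|_D^2=\sum_s\Big(\mu_s^2+\nu\sum_jm_{s,j}^2\Big),\qquad
w_{s,j-1}-w_{s,j}=\frac{2\nu-j+1}{\nu}\,(m_{s,j}-m_{s,j-1}).
\]
The last fraction lies in $[1,2]$. Since $m_{s,0}=0$, the Cauchy--Schwarz inequality shows that $Q_s=\nu\sum_{j=1}^\nu(w_{s,j-1}-w_{s,j})^2$ satisfies
\[
\max_jm_{s,j}^2\le Q_s\le16\nu\sum_jm_{s,j}^2 .
\]
The other terms of $Q$ are $(\mu_s-m_{s,\nu}-\mu_{s+1}-\frac1\nu\sum_jm_{s+1,j})^2$, where the quantities of block $\nu+1$ are zero. Their sum is at most $8\sum_s\mu_s^2+8\sum_{s,j}m_{s,j}^2\le8\|x\|_D^2$. This proves the upper bound. For the lower bound, Cauchy--Schwarz gives $w_l^2\le2\nu Q$ for all $l$. Hence $\mu_s^2=(w_{s,\nu}+m_{s,\nu})^2\le4\nu Q+2Q_s$, and $\|x\|_D^2\le(4\nu^2+2+\nu^2)Q\le6\nu^2Q$.

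\emph{The adversary.} We construct a configuration step by step, together with orthonormal vectors $v_1,\dots,v_L$ close to $v_1',\dots,v_L'$. With $V=(v_1,\dots,v_L)$, the matrix will be
\[
A=I+V(T-I)V^T .
\]
Fix any signs in the first block, and set $v_1=v_1'$ and $b=a_1$. We treat the output as one more query, and append zero queries until all the $v_l$ are defined.

After receiving the query $x_k$, let $X_k=\operatorname{span}\{x_1,\dots,x_k,v_1,\dots,v_k\}$ and let $(s,j)$ be pair number $k+1$. If $j=0$, consider uniformly random signs on block $s$. If $j\ge1$, consider a uniformly random group $G_{s,j}\subset R_{s,j-1}$. In both cases
\[
\mathbb E\,[v_{k+1}'v_{k+1}'^T]\preceq I/(\nu N).
\]
This is immediate for random signs. For a random group, $\varepsilon v'_{k+1}$ is a uniformly random permutation of a zero-sum unit vector on $R_{s,j-1}$, so its second moment matrix has norm $1/(|R_{s,j-1}|-1)\le1/(\nu N)$. We can therefore fix a choice for which the projection of $v_{k+1}'$ onto $X_k$ has squared norm at most $2L/(\nu N)\le3\nu/N$. Let $v_{k+1}$ be the normalized projection of $v_{k+1}'$ onto $X_k^\perp$. Then $\|v_{k+1}-v_{k+1}'\|_2^2\le6\nu/N$.

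Every $v_l$ with $l>k$ will be orthogonal to $x_k$, and $T$ is tridiagonal. So $Ax_k$ is determined by $v_1,\dots,v_{k+1}$, and we return it.

At the end, $\|V-V'\|^2\le6\nu L/N\le9\nu^3/N$. By \eqref{ideal}, $\|T-I\|\le24\nu^2$. Consequently
\[
\|A-A'\|\le144\,\nu^{7/2}N^{-1/2}\le1/(12\nu^2).
\]
Since $D\succeq I$, it follows that $D/(12\nu^2)\preceq A\preceq25D$, so $\kappa^*(A)\le300\nu^2$. The projection of $e_i$ onto $E$ has squared norm at most $1/N$, so $|A_{ii}-1|\le24\nu^2/N+1/(12\nu^2)\le1/4$.

\emph{The error.} With $\hat w_l=\|a_l\|_2\,v_l^Tx$ and $\hat w_{L+1}=0$,
\[
\varphi(x)\equiv\tfrac12x^TAx-b^Tx=\sum_{l=1}^L\Big[\frac{\gamma_l}2(\hat w_l-\hat w_{l+1})^2-(\hat w_l-\hat w_{l+1})\Big]+\tfrac12\|(I-VV^T)x\|_2^2 .
\]
Thus $\min\varphi=-\frac12\sum_l1/\gamma_l=-\nu$. The output is query number at most $\nu^2/2+1\le L/2$, so it has $\hat w_l=0$ for $l>L/2$. Hence $\varphi(\hat x)\ge-\frac12\sum_{l\le L/2}1/\gamma_l=-\nu/2$. The identity $\varphi(x)-\min\varphi=\frac12\|x-x^*\|_A^2$, applied at $\hat x$ and at $0$, completes the proof.
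\end{proof}

A value and a gradient of $\varphi$ cost one product. The theorem therefore applies to every deterministic rule that builds metrics from values and gradients, including secant, hypergradient and backtracking rules. None can guarantee $(\kappa^*)^{1-c}\operatorname{polylog}(n)$ evaluations for a fixed $c>0$, whatever extrapolation it uses.

\subsection{Access to the majorant is necessary}
For quadratic $f$, products with the Hessian can be obtained from gradients. For general $f$, gradients cannot replace products with $M$.

\begin{Thm}\label{thm:bb}
Let $n\ge8$. Consider a randomized algorithm that evaluates $f$ and $\nabla f$ at no more than $n/8-1$ points and outputs $\hat x$. There is a problem satisfying (A1)--(A3), with $g=0$, $Y=\R^n$ and $\Gamma=17n^5$, that has a minimizer $x^*$ with $R(x^*)\le1$ and for which $f(\hat x)-f(x^*)\ge1/8$ with probability at least $1/2$.
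\end{Thm}
\begin{proof}
Let $\xi_1,\dots,\xi_n$ be independent standard exponential variables and $K=4n^2$. For $I\subseteq[n]=\{1,\dots,n\}$ define the convex function
\[
f_I(x)=\tfrac12(\one^Tx-1)^2+\max_{a\in\R^I,\ \|a\|_1\le1}\Big\{\sum_{j\in I}(Ka_jx_j-\xi_j|a_j|)-\frac{\|a\|_2^2}{2n}\Big\}.
\]
The maximand is $(1/n)$-strongly concave in $a$. Hence $f_I$ is differentiable and satisfies \eqref{major} with $M=\one\one^T+nK^2\diag(\one_I)$. Also $f_I\ge0$. For $I=[n]\setminus\{i\}$ we have $f_I(e_i)=0$, and $R(e_i)\le1$ by \eqref{sparse}.

With probability at least $1-ne^{-n}\ge3/4$ we have $\max_j\xi_j\le n$. On this event $f_{[n]}\ge1/8$ everywhere. Indeed, either $\one^Tx\le1/2$, or some $|x_j|\ge1/(2n)$ and then the maximum is at least $2n-n-1$.

Run the algorithm on $f_{[n]}$, counting the output as a query. At a query $x$ put $\beta_j=K|x_j|-\xi_j$, and say that $j$ is \emph{exposed} if $\beta_j\ge\max_l\beta_l-1/n$. The maximizer $a$ is supported on exposed indices, since otherwise moving a little mass to an index of largest $\beta_l$ would increase the maximand. So the answer is determined by the exposed indices and their values $\xi_j$. If $i$ is never exposed, the run on $f_{[n]\setminus\{i\}}$ with the same random bits is identical, including the value at $\hat x$.

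Condition on the random bits and on all data exposed before a query. The variables $\xi_j$ not yet exposed are independent exponentials, each conditioned to exceed a known threshold. Condition further on the index $l$ that maximizes $\beta_l$ among them, and on $\beta_l$. The others remain independent exponentials conditioned to exceed thresholds $c_j\ge K|x_j|-\beta_l$. Such a $j$ is exposed only if $\xi_j\le c_j+1/n$, which has probability at most $1/n$. Each query thus exposes at most two new indices in expectation, and the whole run at most $n/4$.

Some $i$ is therefore exposed with probability at most $1/4$. For this $i$, the algorithm has error at least $1/8$ on $f_{[n]\setminus\{i\}}$ with probability at least $1/2$. By averaging, the same is true for some fixed $\xi$.
\end{proof}

On the same problems Algorithm \ref{alg:main}, started at $0$, brings the error below $1/8$ in $\cO(\log^3n)$ iterations.

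\section{Conclusions}\label{sec:concl}
A forward--backward method with extrapolation can match the guarantee of the best diagonal metric, with a polylogarithmic overhead that includes the cost of choosing its metrics. For positive definite linear systems this gives $\tO(\sqrt{\kappa^*})$ matrix--vector products, while the deterministic complexity of halving the error is $\Theta(\kappa^*)$.

These are complexity results. The constants and the powers of the logarithm are large, we have run no experiments, and we do not claim that Algorithm \ref{alg:main} is competitive in practice as stated. We have not proved convergence of its iterates. The method also does not output a nearly optimal preconditioner, so it does not settle whether one can be computed with $\tO(\sqrt{\kappa^*})$ products. Two further questions remain: whether Step 2 can be implemented efficiently for nonseparable $g$, and what randomized methods can achieve from gradients alone when $f$ is strongly convex but not quadratic.

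\end{document}
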